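\documentclass{amsart}

\usepackage{amssymb}

\title[Numerical equivalence on Hilbert modular varieties]
{Homological and numerical equivalence for Hilbert modular varieties in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand\bA{\mathbb A}
\newcommand\bT{\mathbb T}
\newcommand\bC{\mathbf C}
\newcommand\bF{\mathbf F}
\newcommand\bQ{\mathbf Q}
\newcommand\bR{\mathbf R}
\newcommand\bZ{\mathbf Z}
\newcommand\cH{\mathcal H}
\newcommand\cO{\mathcal O}
\newcommand\fa{\mathfrak a}
\newcommand\fb{\mathfrak b}
\newcommand\Qlb{\overline{\bQ}_{\ell}}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}
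\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\begin{abstract}
We prove that $\ell$-adic homological equivalence agrees with numerical equivalence, for a set of primes $\ell$ of positive density, on all powers of the reduction of a Hilbert modular variety modulo almost every totally split prime. The main step is to determine the joint spectrum of the partial Frobenius morphisms.
\end{abstract}

\maketitle

\section{Introduction}
We consider Grothendieck's standard conjecture $D$ for the special fibres of Hilbert modular varieties and of their compact quaternionic forms.
Let $p$ be a prime and $k=\overline{\bF}_p$. For a smooth projective variety $Z$ over $k$ and a prime $\ell\neq p$, the conjecture $D(Z,\ell)$ says that every numerically trivial cycle on $Z$ has class zero in $H^*(Z,\bQ_{\ell})$.

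Let $F$ be a totally real field of degree $d\geq 2$, with ring of ad\`eles $\bA$. Let $B$ be a quaternion algebra over $F$ that is split at all real places, and put $G=B^{\times}$.
Let $K\subset G(\bA_f)$ be a sufficiently small open compact subgroup; in particular, it lies in a principal congruence subgroup whose level is an integer $\geq 3$.
Suppose that $p$ is unramified in $F$, that $B$ is split above $p$, and that $K=K^p\GL_2(\cO_F\otimes\bZ_p)$.
The Shimura variety
\[
G(F)\backslash (\bC\smallsetminus\bR)^d\times G(\bA_f)/K
\]
has a smooth model over $\bZ_{(p)}$, and we write $Y$ for its fibre over $k$.
If $B$ is a division algebra, then $Y$ is projective and we put $X=Y$.
If $B=M_2(F)$, then $Y$ is a Hilbert modular variety, and $X$ denotes the fibre of a smooth projective toroidal compactification \cite{Rapoport}, \cite[Section 2]{TX16}.

Let $\Pi$ be the finite set of cuspidal automorphic representations $\pi$ of $G(\bA)$ whose real components are the discrete series of weight $2$ with trivial central character, and for which $\pi^K:=\pi_f^K$ is nonzero.
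If $K$ is hyperspecial at a place $v$ with uniformizer $\varpi_v$, let $T_v$ and $S_v$ be the Hecke operators given by $\diag(\varpi_v^{-1},1)$ and $\varpi_v^{-1}$.
Their eigenvalues $\theta_{\pi}(T_v)$, $\theta_{\pi}(S_v)$ on $\pi^K$ generate a number field $\bQ(\pi)$.
Let $\alpha_{\pi,v}$, $\beta_{\pi,v}$ be the roots of the Hecke polynomial
\[
x^2-\theta_{\pi}(T_v)\,x+\#(\cO_F/v)\,\theta_{\pi}(S_v).
\]

If $E$ is a CM field that is Galois over $\bQ$, we call a prime $\ell\neq p$ \emph{good for $E$} when the complex conjugation lies in the decomposition groups of $E$ at $\ell$. By Chebotarev's theorem, such primes have density at least $1/[E:\bQ]$.

\begin{thm}\label{main}
Assume that $p$ splits completely in $F$, and that $\alpha_{\pi,v}\neq\beta_{\pi,v}$ for all $\pi\in\Pi$ and all $v\mid p$.
Then there is a CM field $E$, Galois over $\bQ$, such that $D(X^n,\ell)$ holds for every $n\geq 1$ and every $\ell$ that is good for $E$.

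The assumption is satisfied by every totally split $p$ that is unramified in the fields $\bQ(\pi)$, $\pi\in\Pi$. For given $F$, $B$ and $K$, it therefore excludes only finitely many totally split primes.
\end{thm}

There is no restriction on the dimension, on the codimension of the cycles, or on the forms in $\Pi$, which may be base changes or have complex multiplication.
One can also take products of different such varieties with an abelian variety; see Corollary \ref{products}.

Conjecture $D$ is classical for divisors. Clozel \cite{Clozel} proved it for abelian varieties over finite fields and a set of $\ell$ of positive density, and Theorem \ref{main} is the same statement for the varieties $X^n$.
Abelian fourfolds over arbitrary fields were treated by Ancona \cite{Ancona} for infinitely many $\ell$ and by Broe \cite{Broe} in general. The preprint \cite{OpenAI} obtains the Tate conjecture for abelian varieties over finite fields, which removes the restriction on $\ell$ from Clozel's theorem.
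These results do not apply to $X$, whose motive is not known to be of abelian type in general.
On the side of Shimura varieties, Tian-Xiao \cite{TX19} and Xiao-Zhu \cite{XZ} proved the Tate conjecture for the parts of the middle cohomology of certain special fibres where the Satake parameter is general.
The powers of $X$ carry further Tate classes for which no cycles are known (Remark \ref{exotic}), and our proof does not need them to be algebraic.

\begin{rem}
We do not prove $D(X^n,\ell)$ for every $\ell$.
Besides totally split primes, we only treat inert primes, under a stronger assumption; see Theorem \ref{inert}.
\end{rem}

Clozel's argument uses the complex multiplication of an abelian variety to cut its cohomology into lines. We use the Hecke algebra and the partial Frobenius morphisms $\varphi_v\colon Y\to Y$, $v\mid p$, for this purpose.
The $\pi$-part of $H^d_c(Y,\Qlb)$ has the form $\pi^K\otimes U_{\pi}$ with $\dim U_{\pi}=2^d$, and the $\varphi_v$ act on $U_{\pi}$ by pullback. We identify $\Qlb$ with $\bC$.

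\begin{thm}\label{spectrum}
Assume that $p$ splits completely in $F$. For every $\ell\neq p$, every $\pi\in\Pi$ and every $(a_v)\in\bZ^d$,
\[
\tr\Bigl(\prod_{v\mid p}\varphi_v^{a_v}\Bigm| U_{\pi}\Bigr)=\prod_{v\mid p}\bigl(\alpha_{\pi,v}^{a_v}+\beta_{\pi,v}^{a_v}\bigr).
\]
In particular, if $\alpha_{\pi,v}\neq\beta_{\pi,v}$ for all $v\mid p$, then each element of $\prod_v\{\alpha_{\pi,v},\beta_{\pi,v}\}$ occurs exactly once as a joint eigenvalue.
\end{thm}

When all $a_v$ are equal, this is the known formula for the total Frobenius; see \cite{BL} for the Hilbert case. That formula is not sufficient for us: if $\pi$ is a base change from $\bQ$, the total Frobenius has at most $d+1$ distinct eigenvalues on $U_{\pi}$.
The Eichler-Shimura relation for $\varphi_v$, proved by Nekov\'a\v r \cite[Appendix]{Nekovar} and generalized by Lee \cite{Lee}, shows that the joint eigenvalues lie in $\prod_v\{\alpha_{\pi,v},\beta_{\pi,v}\}$, but it does not give their multiplicities.
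The expected multiplicities are recorded, in terms of twisted partial Frobenii, as Conjecture 5.18 in the arXiv version of \cite{TX16}, where it is suggested that a trace formula might prove them.

We prove Theorem \ref{spectrum} by the point counting method of Ihara and Langlands. As in the treatment of Igusa varieties in \cite{HT}, we count points on a single Newton stratum, here the ordinary one. The contribution of each other stratum is periodic in one of the exponents $a_v$, and a difference operator removes it.

\section{Conjugating algebraic classes}\label{conjugation}
We put the argument of \cite{Clozel} in a form that is stable under products. See \cite[Section 5]{Milne:AIM} for another abstract version.

Fix $\ell\neq p$ and an isomorphism $\bZ_{\ell}(1)\cong\bZ_{\ell}$ over $k$.
Let $Z$ be smooth, projective and equidimensional over $k$, not necessarily connected.
Put $H(Z)=H^*(Z,\bQ_{\ell})\otimes\Qlb$, with its Poincar\'e pairing $\langle\ ,\ \rangle$, and let $A(Z)\subset H(Z)$ be the $\Qlb$-span of the cycle classes.
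An endomorphism of $H(Z)$ is \emph{algebraic} if it is induced by an element of $A(Z\times Z)$. Algebraic endomorphisms form an algebra, and they preserve $A(Z)$.

Fix $\sigma\in\Gal(\Qlb/\bQ_{\ell})$. It acts on $H(Z)$ through the coefficients. It preserves $A(Z)$, and $\langle\sigma x,\sigma y\rangle=\sigma\langle x,y\rangle$.

\begin{defn}
We say that $Z$ is \emph{$\sigma$-split} if $H(Z)=\bigoplus_j W_j$, where each $W_j$ lies in the even or the odd part of $H(Z)$, and
\begin{enumerate}
\item every element of $\prod_j\End(W_j)$ is algebraic;
\item $\langle W_i,\sigma W_j\rangle=0$ for $i\neq j$.
\end{enumerate}
\end{defn}

\begin{prop}\label{Clozel}
A product of $\sigma$-split varieties is $\sigma$-split. If $Z$ is $\sigma$-split, then $D(Z,\ell)$ holds.
\end{prop}

\begin{proof}
For $Z\times Z'$, use the summands $W_i\otimes W'_j$. A tensor product of algebraic endomorphisms is induced by the exterior product of the correspondences, which gives (1). On these summands the Poincar\'e pairing is, up to sign, the product of the two pairings, which gives (2).

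Let $x=\sum x_j$ be a nonzero element of $A(Z)$, and choose $j$ with $x_j\neq 0$.
By (1), every element of $W_j$ is the image of $x$ under an algebraic endomorphism. Hence $W_j\subset A(Z)$, and so $\sigma W_j\subset A(Z)$.
As $H(Z)=\bigoplus_i\sigma W_i$, Poincar\'e duality and (2) give $y\in W_j$ with
\[
\langle x,\sigma y\rangle=\langle x_j,\sigma y\rangle\neq 0.
\]
Thus $x$ pairs nontrivially with some cycle class.
\end{proof}

The next two lemmas serve to check the conditions.

\begin{lem}\label{criterion}
Let $H(Z)=M\oplus N$ be an orthogonal decomposition in which $M$ lies in a single degree and $N$ is spanned by cycle classes. Then the projector onto $M$ is algebraic.

Let $R\subset\End(M)$ be a subalgebra whose elements, extended by zero on $N$, are algebraic. Suppose that $M$ is a direct sum of pairwise non-isomorphic simple $R$-modules $W_j$ with $\langle W_i,\sigma W_j\rangle=0$ for $i\neq j$. Then $Z$ is $\sigma$-split.
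\end{lem}

\begin{proof}
The pairing is nondegenerate on $N$, so the subspace $N\otimes N$ of $A(Z\times Z)$ induces all of $\End(N)$ and acts by zero on $M$. This gives the first claim.
By the density theorem, $R=\prod_j\End(W_j)$. Finally $\sigma N=N$, hence $\sigma M=M$. So $N$ and the $W_j$ form the required decomposition.
\end{proof}

\begin{lem}\label{orthogonal}
Let $M\subset H(Z)$ be a $\sigma$-stable subspace. Let $P$ be a commutative $\bQ$-algebra with an involution $\dagger$. Suppose that $P$ acts on $M$, commuting with $\sigma$, and that $\langle ux,y\rangle=\langle x,u^{\dagger}y\rangle$.
Let $\chi\neq\psi$ be homomorphisms $P\to\Qlb$ such that $\sigma(\psi(u^{\dagger}))=\psi(u)$ for all $u\in P$. Then the eigenspaces satisfy $\langle M_{\chi},\sigma M_{\psi}\rangle=0$.
\end{lem}

\begin{proof}
For $y\in M_{\psi}$ we have $u^{\dagger}\sigma y=\sigma(u^{\dagger}y)=\psi(u)\sigma y$. So, for $x\in M_{\chi}$,
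\[
\chi(u)\langle x,\sigma y\rangle=\langle x,u^{\dagger}\sigma y\rangle=\psi(u)\langle x,\sigma y\rangle. \qedhere
\]
\end{proof}

Let $E$ be a CM field that is Galois over $\bQ$. We say that $E$ \emph{splits} $Z$ if $Z$ is $\sigma$-split whenever $\ell\neq p$ and $\sigma\in\Gal(\Qlb/\bQ_{\ell})$ induces the complex conjugation on the copy of $E$ in $\Qlb$.
Such a $\sigma$ exists exactly when $\ell$ is good for $E$. If $E$ splits $Z$, so does every larger Galois CM field.

\section{Cohomology of Hilbert modular varieties}\label{cohomology}
In this section $p$ need not be split. Fix $\ell\neq p$ and an isomorphism $\bC\cong\Qlb$. All cohomology has coefficients in this field.

Let $\cH$ be the Hecke algebra of $(G(\bA_f^p),K^p)$, with $\vol(K^p)=1$. Each $\pi^K$ is a simple $\cH$-module.
For $h\in G(\bA_f^p)$, let $Y_h$ be the special fibre at level $K\cap hKh^{-1}$. It has finite \'etale maps $c_1,c_2\colon Y_h\to Y$, where $c_1$ is right translation by $h$ and $c_2$ is the projection. The double coset $K^phK^p$ acts on cohomology by $c_{2*}c_1^*$.
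Let $\bT\subset\cH$ be the $\bQ$-algebra generated by $T_w$ and $S_w^{\pm1}$ for the places $w\nmid p$ at which $K$ is hyperspecial. The adjoints for Poincar\'e duality are
\[
T_w^{\dagger}=S_w^{-1}T_w,\qquad S_w^{\dagger}=S_w^{-1}.
\]
Since $\pi\in\Pi$ is unitary, $\theta_{\pi}(u^{\dagger})=\overline{\theta_{\pi}(u)}=\theta_{\pi^{\vee}}(u)$ for $u\in\bT$.

The boundary of the integral compactification is a relative normal crossing divisor. So $H^*_c(Y)$, $H^*(X)$ and $H^*(Y)$ agree with the cohomology of the complex fibres, compatibly with cup products and Hecke operators. We use the following known facts. See \cite{MS} for the compact case, and \cite{Harder} and \cite[Chapter III]{Freitag} for the Hilbert case. Strong multiplicity one separates the systems of eigenvalues.

\begin{itemize}
\item[(H1)] For $\pi\in\Pi$, the generalized $\theta_{\pi}$-eigenspace $V_{\pi}$ of $\bT$ in $H^*_c(Y)$ lies in degree $d$. It maps isomorphically to the corresponding generalized eigenspace in $H^*(Y)$. As an $\cH$-module, $V_{\pi}=\pi^K\otimes U_{\pi}$ with $\dim U_{\pi}=2^d$.
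\item[(H2)] The image of $H^*(X)\to H^*(Y)$ is the sum of the images of the $V_{\pi}$ and of the universal cohomology. On each component of the complex fibre, the latter is spanned by monomials in the Chern classes of the $d$ automorphic line bundles whose sum is $\Omega^1$. Its Hecke eigenvalues are those of one-dimensional automorphic representations.
\end{itemize}

Put $V=\bigoplus_{\pi\in\Pi}V_{\pi}$, and let $j_!\colon H^*_c(Y)\to H^*(X)$ be the natural map.

\begin{prop}\label{boundary}
The map $j_!$ identifies $V$ with a subspace $M\subset H^d(X)$, and there is an orthogonal decomposition $H(X)=M\oplus N$ with $N$ spanned by cycle classes.

Let $\Gamma$ be a $d$-dimensional cycle on $Y\times Y$, proper over both factors, whose action on $H^d_c(Y)$ preserves $V$. Then the resulting endomorphism of $M$, extended by zero on $N$, is algebraic.
\end{prop}

\begin{proof}
By (H1) and Poincar\'e duality on $Y$, the pairing of $V_{\pi}$ with $V_{\pi^{\vee}}$ is perfect. So the pairing on $V$ is nondegenerate. As $j_!$ respects the pairings, it is injective on $V$ and $H(X)=M\oplus M^{\perp}$.

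On the complex fibre, the kernel of $H^*(X)\to H^*(Y)$ is the sum of the Gysin images of the cohomology of the normalized boundary components \cite[8.2.8]{Deligne}. These are smooth projective toric varieties, so this kernel is spanned by cycle classes.
Extend the line bundles in (H2) to the compactification. Let $N$ be the span of the kernel and of the monomials in their Chern classes, taken on each component. Cycles specialize, so $N$ is spanned by cycle classes on $X$.
By (H2), $H(X)=M+N$. The restriction of $N$ to $Y$ is the universal cohomology, which is orthogonal to $V$ because of its Hecke eigenvalues. Hence $N=M^{\perp}$.

Let $\overline{\Gamma}$ be the closure of $\Gamma$ in $X\times X$. For $x,y\in V$, the class $x\otimes y$ has compact support in $Y\times Y$, so
\[
\langle\overline{\Gamma}j_!x,j_!y\rangle=\langle\Gamma x,y\rangle=\langle j_!\Gamma x,j_!y\rangle.
\]
The endomorphism in question is therefore $e\circ\overline{\Gamma}\circ e$, where $e$ is the projector onto $M$. It is algebraic by Lemma \ref{criterion}.
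\end{proof}

\section{Proof of Theorem \ref{spectrum}}
Assume that $p$ splits completely in $F$. In this section $v$ runs through the $d$ places above $p$.

We recall the moduli description; see \cite{Milne:points}, \cite{Rapoport}, \cite[Appendix]{Nekovar}.
A point of $Y(k)$ is a pair $(A,\eta)$ up to prime-to-$p$ isogeny. Here $A$ is an abelian variety of dimension $2d$ with an action of a maximal order of $B$, its Lie algebra is free over $\cO_F\otimes k$, and $\eta$ is a $K^p$-level structure. (If $B=M_2(F)$, then $A$ is the square of a Hilbert-Blumenthal abelian variety.)
By Morita equivalence, $A[v^{\infty}]$ is the square of a $p$-divisible group of height $2$ and dimension $1$. We call the point \emph{ordinary} or \emph{supersingular at $v$} according to the type of this group.

The morphism $\varphi_v$ divides $A$ by the $v$-part of the kernel of Frobenius. It is defined over $\bF_p$, and it is finite, flat and radicial of degree $p$. In particular it acts invertibly on cohomology.
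The $\varphi_v$ commute with each other and with $\cH$, and their product is the Frobenius $\Frob$ of $Y$. For $a=(a_v)$, put $\varphi^a=\prod_v\varphi_v^{a_v}$.

Let all $a_v$ be positive, and let $J$ be a set of places above $p$. If $f$ is the characteristic function of $K^phK^p$, let $N_J(a,f)$ be the number of $y\in Y_h(k)$ that are supersingular exactly at the places in $J$ and satisfy
\[
\varphi^a(c_1(y))=c_2(y).
\]
This number is finite, since $\varphi^a$ has zero differential and $c_2$ is \'etale. Extend the definition to $f\in\cH$ by linearity.

We apply Fujiwara's trace formula \cite[5.4.5]{Fujiwara}, \cite[2.3.2]{Varshavsky} to the correspondence $(\varphi^b\circ c_1,c_2)$, whose first map is proper and whose second map is \'etale. It says that, after composing with a sufficiently high power of $\Frob$, the trace on $H^*_c$ is the number of fixed points. Thus, given $f\in\cH$ and $b\in\bZ_{\geq 0}^d$, we have
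\begin{equation}\label{Lefschetz}
\sum_i(-1)^i\tr\bigl(f\varphi^a\mid H^i_c(Y)\bigr)=\sum_J N_J(a,f)
\end{equation}
for $a=b+(n,\dots,n)$ and all sufficiently large $n$.

\begin{lem}\label{periodic}
There is an integer $m\geq 1$ such that, for $v\in J$, the number $N_J(a,f)$ does not change when $a_v$ is replaced by $a_v+m$.
\end{lem}

\begin{proof}
On a one-dimensional formal group of height $2$, the kernel of the square of Frobenius is the $p$-torsion. So $\varphi_v^2$ acts by $A\mapsto A/A[v]$ on the points that are supersingular at $v$.
This map is the action of the central element $\varpi_v^{-1}$. It has finite order on $Y(k)$, because the centre acts through a ray class group. Take for $m$ a common multiple of twice these orders.
\end{proof}

We next count the ordinary fixed points. Put $C=F^{\times}\cap K$ and $\widehat{C}=\bA_f^{\times}\cap K$, and give $\widehat{C}$ volume $1$.
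Consider the conjugacy classes of $\gamma\in G(F)$ such that $L=F[\gamma]$ is a totally imaginary quadratic extension of $F$ and, for each $v$, the eigenvalues of $\gamma$ at $v$ have valuations $-a_v$ and $0$.
The group $C$ acts on these classes by multiplication. The action is free, since $z\gamma\sim\gamma$ forces $z^2=1$, and $-1\notin K$. Let $\Gamma(a)$ be the set of orbits.
For $\gamma\in\Gamma(a)$, put
\[
\mu_{\gamma}=\vol\bigl((L^{\times}/C)\backslash(\bA_{L,f}^{\times}/\widehat{C})\bigr),\qquad
O_{\gamma}(f)=\int_{(\bA_{L,f}^p)^{\times}\backslash G(\bA_f^p)}f(g^{-1}\gamma g)\,dg.
\]
The same Haar measure on $(\bA_{L,f}^p)^{\times}$ is used in both. The maximal compact subgroup $\cO_{L,p}^{\times}$ of $L_p^{\times}=(L\otimes\bQ_p)^{\times}$ has volume $1$.

\begin{lem}\label{ordinary}
We have $N_{\emptyset}(a,f)=\sum_{\gamma\in\Gamma(a)}\mu_{\gamma}O_{\gamma}(f)$.
\end{lem}

\begin{proof}
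We use the ordinary case of the description of $Y(k)$ by isogeny classes \cite{Milne:points}, \cite{BL}.
By Honda-Tate theory, the ordinary isogeny classes correspond to the isomorphism classes of pairs $(L,(w_v))$. Here $L$ is a totally imaginary quadratic extension of $F$ that embeds in $B$ and splits at every $v$, and $w_v$ is a place of $L$ above $v$. The field $L$ is the algebra of $B$-linear endomorphisms up to isogeny, and $w_v$ corresponds to the connected part of $A[v^{\infty}]$.
An ordinary $p$-divisible group over $k$ is the product of its connected and \'etale parts. So the points in the isogeny class are
\[
L^{\times}\backslash\bigl(G(\bA_f^p)/K^p\times L_p^{\times}/\cO_{L,p}^{\times}\bigr).
\]
Hecke correspondences act on the first factor, and $\varphi_v$ multiplies the second by $\varpi_{w_v}^{-1}$.

The stabilizer in $L^{\times}$ of any pair $(gK^p,x)$ is $C$. Indeed, if $\delta$ is in the stabilizer, then $\delta/\bar{\delta}$ is a root of unity congruent to $1$ modulo an integer $\geq 3$, so $\delta\in F$.
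Hence, for $f$ the characteristic function of $K^phK^p$, the number of fixed points $y$ for which $c_2(y)$ is the class of $(gK^p,x)$ equals
\[
\sum_{\gamma}f(g^{-1}\gamma g),
\]
where $\gamma$ runs through the elements of $L^{\times}/C$ that lie in $\prod_v\varpi_{w_v}^{-a_v}\cdot\cO_{L,p}^{\times}$.
Summing the term of $\gamma$ over the isogeny class and unfolding gives $\mu_{\gamma}O_{\gamma}(f)$.
Since all $a_v$ are positive, $\gamma$ determines $L$ and the $w_v$. So the triples $(L,(w_v),\gamma\bmod C)$ correspond bijectively to the elements of $\Gamma(a)$.
\end{proof}

The same sum is the geometric side of a trace formula at Iwahori level.
Let $I\subset\GL_2(\bQ_p)$ be the standard Iwahori subgroup, with volume $1$. For $r\geq 1$, let $u_r$ be the characteristic function of $I\diag(p^{-r},1)I$. We need two properties of it.

First, $u_r$ is the $r$-th convolution power of $u_1$. For $\pi\in\Pi$, the characteristic polynomial of $u_1$ on the two-dimensional space $\pi_v^I$ is the Hecke polynomial. Therefore
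\begin{equation}\label{Iwahori}
\tr\pi_v(u_r)=\alpha_{\pi,v}^r+\beta_{\pi,v}^r.
\end{equation}

Second, let $e_0$ be an oriented edge of the Bruhat-Tits tree fixed by $I$. The condition $u_r(g^{-1}\gamma g)=1$ means that $\det\gamma$ has valuation $-r$ and that $\gamma$ translates a line through $ge_0$ by $r$ steps, in a direction prescribed by the orientation of $ge_0$.
This is possible exactly when the eigenvalues of $\gamma$ have valuations $-r$ and $0$. In that case the cosets $gI$ satisfying the condition form one orbit under the centralizer of $\gamma$, and the stabilizer is the maximal compact subgroup of the centralizer. So the orbital integral of $u_r$ at $\gamma$ is $1$.

At each real place, take a pseudo-coefficient on $\PGL_2(\bR)$ of the discrete series of weight $2$, and let $f_{\infty}$ be the product of these functions.
Such a pseudo-coefficient has trace $1$ on this discrete series, trace $-1$ on the two characters, and trace $0$ on all other irreducible unitary representations.
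Its regular hyperbolic orbital integrals vanish. Its regular elliptic orbital integrals equal the character value $-1$, when $\bC^{\times}/\bR^{\times}$ has volume $1$; cf.~\cite{Arthur}.

\begin{lem}\label{Selberg}
We have
\[
N_{\emptyset}(a,f)=(-1)^d\sum_{\rho}\tr\rho_{\infty}(f_{\infty})\,\tr\rho_f^p(f)\prod_v\tr\rho_v(u_{a_v}),
\]
where $\rho$ runs through the discrete spectrum of $L^2(G(F)\backslash G(\bA)/F_{\infty}^{\times}\widehat{C})$.
\end{lem}

\begin{proof}
Apply the trace formula to $f_{\infty}\otimes f\otimes\bigotimes_v u_{a_v}$, summed over the finitely many central characters that are trivial on $F_{\infty}^{\times}\widehat{C}$.
The trace on the discrete spectrum equals the sum of the central and elliptic terms. For a division algebra, this is the trace formula for a compact quotient. For $\GL_2$, it is the simple form of the trace formula \cite[Section 7]{GJ}, which holds when the hyperbolic orbital integrals vanish at two places. Here we use $d\geq 2$.

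The central terms vanish, because $u_{a_v}$ vanishes on the centre. By the local computations above, an elliptic class contributes only if it lies in $\Gamma(a)$, and it then contributes $(-1)^d\mu_{\gamma}O_{\gamma}(f)$. We conclude by Lemma \ref{ordinary}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spectrum}]
Fix $\pi\in\Pi$. Only finitely many $\rho$ in Lemma \ref{Selberg} have $\tr\rho_{\infty}(f_{\infty})\neq 0$ and a nonzero vector fixed by $K^p\prod_v I$. By multiplicity one and strong multiplicity one, $\pi$ occurs once among them, and no other has the eigenvalues $\theta_{\pi}$ on $\bT$.
So we can choose $f\in\bT\otimes\bC$ that acts on $H^*_c(Y)$ as the projector onto $V_{\pi}$, acts as $1$ on $\pi^K$, and kills the other such $\rho$.

For $a\in\bZ^d$, put
\[
\Delta(a)=\tr(\varphi^a\mid U_{\pi})-\prod_v\bigl(\alpha_{\pi,v}^{a_v}+\beta_{\pi,v}^{a_v}\bigr)=\sum_t n_t\,t^a.
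\]
Here $t$ runs through a finite subset of $(\bC^{\times})^d$ and $t^a=\prod_v t_v^{a_v}$. The integer $n_t$ is the multiplicity of $t$ as a joint generalized eigenvalue on $U_{\pi}$, minus its multiplicity among the $2^d$ tuples of roots of the Hecke polynomials.
Whenever \eqref{Lefschetz} holds for $a$, Lemma \ref{Selberg} and \eqref{Iwahori} give
\begin{equation}\label{difference}
(-1)^d(\dim\pi^K)\,\Delta(a)=\sum_{J\neq\emptyset}N_J(a,f).
\end{equation}

Let $\tau_v$ be the operator that replaces $a_v$ by $a_v+m$, with $m$ as in Lemma \ref{periodic}. The operator $\prod_v(\tau_v-1)$ kills the right side of \eqref{difference}.
Choose a finite set $\Omega\subset\bZ_{\geq 0}^d$ on which the functions $b\mapsto t^b$ are linearly independent. Choose $n$ so large that \eqref{Lefschetz} holds on the finite set $\Omega+\{0,m\}^d+(n,\dots,n)$. Then
\[
\sum_t n_t\Bigl(\prod_v t_v^n(t_v^m-1)\Bigr)t^b=0\qquad\text{for all }b\in\Omega.
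\]
Hence $n_t=0$ unless some $t_v$ is a root of unity.

By the Ramanujan conjecture for Hilbert modular forms \cite{Blasius}, we have $|\alpha_{\pi,v}|=|\beta_{\pi,v}|=p^{1/2}$. So $n_t=0$ for every $t\in\prod_v\{\alpha_{\pi,v},\beta_{\pi,v}\}$.
These joint eigenvalues already account for $2^d=\dim U_{\pi}$ dimensions. There are therefore no others, and $\Delta=0$.
\end{proof}

\section{Proof of Theorem \ref{main}}
We start with the last assertion of the theorem. If $\alpha_{\pi,v}=\beta_{\pi,v}$, then
\[
\theta_{\pi}(T_v)^2=4p\,\theta_{\pi}(S_v),
\]
and $\theta_{\pi}(S_v)$ is a root of unity. If $p$ is unramified in $\bQ(\pi)$, the right side has odd valuation at every prime above $p$, which is impossible.

By Proposition \ref{Clozel}, the rest of the theorem follows from the next statement.

\begin{prop}\label{split}
Under the assumption of Theorem \ref{main}, some Galois CM field splits $X$.
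\end{prop}

\begin{proof}
Let $P$ be the Laurent polynomial ring over $\bT$ in variables $\varphi_v$, $v\mid p$. Extend $\dagger$ to $P$ by $\varphi_v^{\dagger}=p\varphi_v^{-1}$.
A pair $(\pi,t)$ with $\pi\in\Pi$ and $t\in\prod_v\{\alpha_{\pi,v},\beta_{\pi,v}\}$ defines a homomorphism $\chi\colon P\to\bC$ that extends $\theta_{\pi}$ and sends $\varphi_v$ to $t_v$. Different pairs give different homomorphisms. Since $|t_v|^2=p$, we have
\begin{equation}\label{unitary}
\chi(u^{\dagger})=\overline{\chi(u)}\qquad(u\in P).
\end{equation}
The group $\operatorname{Aut}(\bC)$ permutes the systems $\theta_{\pi}$, because the cuspidal cohomology is defined over $\bQ$. So it permutes the finitely many $\chi$.
Thus $\chi(P)$ is a number field on which $\dagger$ induces the complex conjugation in every embedding. It is therefore totally real or CM.
Let $E\subset\bC$ be the compositum of these fields and $\bQ(\sqrt{-1})$. It is a Galois CM field, and it does not depend on $\ell$.

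Now let $\sigma\in\Gal(\Qlb/\bQ_{\ell})$ induce the complex conjugation on $E$. Take $H(X)=M\oplus N$ as in Proposition \ref{boundary}.
Let $R\subset\End(M)$ be the algebra generated by $\cH$ and the $\varphi_v$. By that proposition, its elements are algebraic.
By Theorem \ref{spectrum}, the $\varphi_v$ have $2^d$ distinct joint eigenvalues on each $U_{\pi}$. Hence
\[
M=\bigoplus_{\chi}M_{\chi},
\]
where the eigenspace $M_{\chi}$ for the pair $(\pi,t)$ is isomorphic to the simple $\cH$-module $\pi^K$. The $M_{\chi}$ are therefore pairwise non-isomorphic simple $R$-modules.

The action of $P$ is defined on cohomology with coefficients in $\bQ_{\ell}$, so it commutes with $\sigma$. Since $\varphi_v$ has degree $p$, we have $\langle\varphi_vx,\varphi_vy\rangle=p\langle x,y\rangle$, so $\dagger$ is the adjoint.
By \eqref{unitary} and the choice of $\sigma$, we have $\sigma(\chi(u^{\dagger}))=\chi(u)$ for all $\chi$ and $u$.
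Lemma \ref{orthogonal} gives $\langle M_{\chi},\sigma M_{\psi}\rangle=0$ for $\chi\neq\psi$, and Lemma \ref{criterion} shows that $X$ is $\sigma$-split.
\end{proof}

\section{Complements on inert primes}
At an inert prime there is only one partial Frobenius. The Goren-Oort cycles of Tian-Xiao supply the missing correspondences.

\begin{thm}\label{inert}
Let $B=M_2(F)$ and let $p>2$ be inert in $F$. Assume that $(\alpha_{\pi,p}/\beta_{\pi,p})^{2i}\neq 1$ for all $\pi\in\Pi$ and $1\leq i\leq d$. Then some Galois CM field $E$ splits $X$. In particular, $D(X^n,\ell)$ holds for every $n$ and every $\ell$ that is good for $E$.
\end{thm}

Let $\Phi$ be the Frobenius over $\bF_{p^{2d}}$. We use the following results, which hold under the assumption of the theorem.
By \cite{BL}, the eigenvalues of $\Phi$ on $U_{\pi}$ are the distinct numbers
\[
\lambda_s=\alpha_{\pi,p}^{2s}\beta_{\pi,p}^{2(d-s)}\qquad(0\leq s\leq d),
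\]
with multiplicities $\binom{d}{s}$. Write $V_{\pi,s}\subset V_{\pi}$ for the generalized eigenspace of $\lambda_s$, and put $r=\min(s,d-s)$.

If $r\geq 1$, Tian-Xiao \cite{TX19} construct $\binom{d}{r}$ smooth proper subvarieties $Z_{\fa}\subset Y$ of codimension $r$. Each is an $r$-fold iterated $\mathbf P^1$-bundle over the special fibre $Y_{\fa}$ of a proper quaternionic Shimura variety. The construction is defined over $\bF_{p^{2d}}$ and is compatible with $\cH$.
Let $g_{\fa}\colon H^{d-2r}(Y_{\fa})(-r)\to H^d_c(Y)$ be the pullback to $Z_{\fa}$ followed by the Gysin map.
Let $Q_{\fa}$ be the generalized eigenspace of $(\bT,\Phi)$ in the source for $(\theta_{\pi},\lambda_s)$. It is isomorphic to $\pi^K$, by the description of the cohomology of $Y_{\fa}$ in \cite[Appendix A]{TX19}.
The main theorem of \cite{TX19} says that the $g_{\fa}$ induce an isomorphism $\bigoplus_{\fa}Q_{\fa}\cong V_{\pi,s}$. In particular, $\Phi$ acts on $V_{\pi,s}$ as a scalar.

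\begin{proof}[Proof of Theorem \ref{inert}]
Put $P=\bT[\Phi^{\pm1}]$, with $\Phi^{\dagger}=p^{2d^2}\Phi^{-1}$. The pairs $(\theta_{\pi},\lambda_s)$ define homomorphisms $P\to\bC$ that satisfy \eqref{unitary}. Define $E$ from them, and choose $\sigma$, as in the proof of Proposition \ref{split}.
The projectors onto the $V_{\pi,s}$ are algebraic by Proposition \ref{boundary}. By Lemma \ref{orthogonal}, $\langle V_{\pi,s},\sigma V_{\pi',s'}\rangle=0$ unless $(\pi,s)=(\pi',s')$.
So it suffices to decompose each $V_{\pi,s}$ as in Lemma \ref{criterion}. If $r=0$, then $V_{\pi,s}$ is already a simple $\cH$-module.

Let $r\geq 1$ and put $W_{\fa}=g_{\fa}(Q_{\fa})$. The cycle $Z_{\fa}\times_{Y_{\fa}}Z_{\fa}$ acts as the transpose of $g_{\fa}$ followed by $g_{\fa}$. Let $e_{\fa}$ be its restriction to $V_{\pi,s}$, extended by zero. It is algebraic.
Poincar\'e duality on $Y_{\fa}$ pairs $Q_{\fa}$ perfectly with $\sigma Q_{\fa}$. Hence $e_{\fa}$ has image in $W_{\fa}$ and, for $x\in V_{\pi,s}$,
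\[
e_{\fa}x=0\iff\langle x,\sigma W_{\fa}\rangle=0.
\]

Join $\fa$ and $\fb$ by an edge if $\langle W_{\fb},\sigma W_{\fa}\rangle\neq 0$. This relation is symmetric: apply $\sigma$, and use that $\sigma^2$ fixes the eigenvalues and hence preserves $W_{\fa}$.
For a connected component $c$ of the resulting graph, put $W_c=\bigoplus_{\fa\in c}W_{\fa}$. Then $\langle W_c,\sigma W_{c'}\rangle=0$ for $c\neq c'$, and $e_{\fa}$ kills $W_c$ for $\fa\notin c$.

Each $W_c$ is simple under $\cH$ and the $e_{\fa}$. Indeed, let $x\in W_c$ be nonzero. By nondegeneracy, $e_{\fa}x\neq 0$ for some $\fa\in c$. So the submodule generated by $x$ contains $W_{\fa}$. It then contains $W_{\fb}$ for every neighbour $\fb$ of $\fa$, and hence all of $W_c$.
Different $W_c$ are non-isomorphic, since different $e_{\fa}$ act nontrivially on them. Now Lemma \ref{criterion} applies.
\end{proof}

\section{Relation to motives and the Tate conjecture}
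The method combines with Clozel's original case.

\begin{lem}\label{curve}
Every smooth projective connected curve $Z$ over $k$ is split by some Galois CM field.
\end{lem}

\begin{proof}
Let $g$ be the genus of $Z$, and let $\dagger$ be the Rosati involution on the endomorphism algebra of its Jacobian. Let $P$ be maximal among the commutative $\dagger$-stable $\bQ$-subalgebras.
The centralizer of $P$ is spanned by elements with $u^{\dagger}=\pm u$, so it equals $P$ by maximality. Since $\dagger$ is positive, $P$ is a product of totally real and CM fields, on which $\dagger$ is the complex conjugation.
By Tate's theorem \cite{Tate66}, $\dim_{\bQ}P=2g$. So $H^1(Z)$ is a sum of lines on which $P$ acts by distinct characters.
Take a Galois CM field containing the factors of $P$, and apply Lemmas \ref{criterion} and \ref{orthogonal} with $M=H^1(Z)$ and $N=H^0(Z)\oplus H^2(Z)$.
\end{proof}

\begin{cor}\label{products}
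Let $X_1,\dots,X_s$ be varieties over $k$ as in Theorem \ref{main} or Theorem \ref{inert}, possibly for different $F$, $B$ and $K$. Let $A$ be an abelian variety over $k$. There is a Galois CM field $E$ with the following properties for every $\ell$ that is good for $E$.
\begin{enumerate}
\item $D(Z,\ell)$ holds for every smooth projective $Z$ that admits a surjective morphism from some $X_1^{n_1}\times\dots\times X_s^{n_s}\times A^n$.
\item The tensor category of motives modulo $\ell$-adic homological equivalence generated by $X_1,\dots,X_s$ and $A$ is semisimple abelian.
\item Let $Z_0$ be a model over $\bF_q$ of a variety $Z$ as in \textup{(1)}. Suppose that the $\ell$-adic Tate classes of codimension $r$ on $Z_0$ are spanned by cycle classes. Then the order of the pole of $\zeta(Z_0,s)$ at $s=r$ is the rank of the group of codimension $r$ cycles modulo numerical equivalence, and the Tate conjecture in codimension $r$ holds for $Z_0$ at every prime different from $p$.
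\end{enumerate}
\end{cor}

\begin{proof}
Choose a curve with a power that maps onto $A$. Let $E$ split this curve and all the $X_i$. By Proposition \ref{Clozel}, conjecture $D$ holds for all their products.
Pullback along a surjective morphism of smooth projective varieties is injective on cohomology and preserves numerical triviality. This proves (1).
Part (2) follows from (1) and Jannsen's theorem \cite{Jannsen} that numerical motives are semisimple abelian.
For (3), use \cite[Theorem 2.9]{Tate94}. It says that, for any one prime $\ell\neq p$, the Tate conjecture together with conjecture $D$ in codimension $r$ is equivalent to the statement about the pole.
\end{proof}

\begin{rem}\label{exotic}
Let $d=3$, let $p$ be totally split, and let $\pi$ have trivial central character, so that $\alpha_i\beta_i=p$ at the three places above $p$. By Theorem \ref{spectrum}, $U_{\pi}$ has joint eigenvectors with eigenvalues
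\[
(\alpha_1,\alpha_2,\alpha_3),\quad(\alpha_1,\beta_2,\beta_3),\quad(\beta_1,\alpha_2,\beta_3),\quad(\beta_1,\beta_2,\alpha_3).
\]
Frobenius acts on their tensor product by $p^6$, so they give Tate classes in $H^{12}(X^4)$. We do not know whether these classes are algebraic. Under the assumption of Theorem \ref{main} and for good $\ell$, our result says that if one of them is algebraic, then it pairs nontrivially with a cycle.
\end{rem}

\end{document}
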